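\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\sign}{\mathsf{sign}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\txi}{\tilde{\xi}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}

\title{Polynomially Optimal Pseudorandom Generators\\ for Semialgebraic Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polynomial threshold functions (PTFs) are the higher degree analogues of halfspaces and spherical caps. We give an explicit pseudorandom generator that fools degree $d$ PTFs within error $\eps$, on the sphere and in Gaussian space, with seed-length
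\[
O\big(d\log n+d^5\log^4(d/\eps)\big).
\]
This is polynomial in $d$ and in $\log(1/\eps)$ \emph{at the same time}, and so is within a fixed polynomial of the optimum. Earlier generators with polynomial dependence on $d$ paid a factor of at least $1/\eps^2$, and polylogarithmic dependence on $1/\eps$ was known only for $d\le2$. Our generator also fools arbitrary Boolean functions of $s$ PTFs, with seed-length nearly linear in $s$. As a consequence we obtain explicit low-discrepancy sets of quasipolynomial size for semialgebraic subsets of the cube $[0,1]^n$.

The analysis rests on a new, dimension-free division lemma. For any $r$ polynomial vector fields there is a matrix function that fixes all of them, has trace comparable to $r$ on average, and has exponentially decaying Hermite coefficients. We prove this by counting dimensions of spaces of polynomials, and so never have to analyze the singularities of a PTF.
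\end{abstract}

\section{Introduction}

A \emph{polynomial threshold function} (PTF) of degree $d$ is a function $\sign(p(x))$, where $p$ is a real polynomial of degree at most $d$ on $\R^n$, and $\sign(u)$ is $1$ for $u\ge0$ and $0$ otherwise. Degree one gives the halfspaces, whose restrictions to the sphere are the spherical caps. Boolean combinations of PTFs describe the \emph{semialgebraic sets}, which are the basic ranges of discrepancy theory and the basic tests of computation over the reals. We write $\F_{d,s}$ for the class of functions
\[
f(x)=f_0\big(\sign(p_1(x)),\dots,\sign(p_s(x))\big),\qquad \deg p_a\le d,\quad f_0:\{0,1\}^s\to\{0,1\}\text{ arbitrary}.
\]
This paper is about pseudorandom generators (PRGs) for this class.

\begin{definition}[PRG w.r.t.\ a distribution $\nu$]
A map $\mathcal G:\{0,1\}^\ell\to\R^n$ fools $\F_{d,s}$ with error $\eps$ w.r.t.\ $\nu$ if every $f\in\F_{d,s}$ satisfies
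\[
\big|\E_{x\sim\nu}[f(x)]-\E_{y\sim\{0,1\}^\ell}[f(\mathcal G(y))]\big|\le\eps .
\]
We call $\ell$ the \emph{seed-length}. The generator is \emph{explicit} if it runs in time $\poly(n,d,s,\log(1/\eps))$.
\end{definition}

For a single PTF, a random construction has seed-length $O(d\log n+\log(1/\eps))$. For $d=1$, on the sphere and in Gaussian space, Kothari and Meka \cite{KM15} came within a factor $\log\log(1/\eps)$ of this bound, using orthogonal designs whose construction was completed in \cite{OSP23}.

For higher degrees, work has proceeded along two separate lines. The first improves the dependence on the error. After Meka and Zuckerman \cite{MZ13}, Kane obtained seed-length $2^{O(d)}\eps^{-4.1}\log n$ \cite{Kan11}, and then $O_{c,d}(\eps^{-c}\log n)$ for every $c>0$ \cite{Kan14}. For $d=2$ he reached $O(\log^6(1/\eps)\log n\log\log(n/\eps))$, and pointed to the size of the known decompositions of polynomials as the obstacle for $d\ge3$ \cite{Kan15}. The second line improves the dependence on the degree. O'Donnell, Servedio, Tan and Kane \cite{OSTK21} and Kelley and Meka \cite{KM22} obtained $\poly(d/\eps)\log n$, and Yao and Zhao \cite{YZ25} obtained $\poly(s,d,1/\eps)\log n$ for $\F_{d,s}$. To our knowledge, no seed-length $o(n)$ was known for, say, $d=\log^2n$ and $\eps=1/n$.

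We achieve the goals of both lines with one generator. Throughout, $\eps\in(0,1/2]$ and
\[
\Lambda=\log(ds/\eps).
\]

\begin{theorem}[Main Theorem]\label{thm:main}
For all $n,d,s,\eps$, there are explicit PRGs that fool $\F_{d,s}$ with error $\eps$, w.r.t.\ the Gaussian distribution on $\R^n$ and w.r.t.\ the uniform distribution on $\Sph^{n-1}$, with seed-length
\[
O\big(d\log n+d^5(s+\Lambda)\Lambda^3\big).
\]
\end{theorem}

In Gaussian space, with $2\le d\le n$ and $s\le n$, every generator needs seed-length $\Omega(d\log(n/d)+s+\log(1/\eps))$. Indeed, the support cannot lie in the zero set of a nonzero polynomial of degree $\lfloor d/2\rfloor$, it must meet half the orthants of the first $s$ coordinates, and no atom can have mass above $2\eps$. Thus Theorem~\ref{thm:main} is optimal in $n$, optimal in $s$ up to logarithmic factors, and within a polynomial of optimal in $d$ and $\log(1/\eps)$. We do not claim that the exponents are best possible. In particular, for a single halfspace \cite{KM15} remains better.

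Having both dependences at once lets us pay for approximations by raising the degree. In this way we reach the classical setting of numerical integration.

\begin{theorem}[Solid cube]\label{thm:cube}
There is an explicit PRG that fools $\F_{d,s}$ with error $\eps$ w.r.t.\ the uniform distribution on $[0,1]^n$, with seed-length $O(s\,d^8\log^8(nds/\eps))$.
\end{theorem}

So when $d$, $s$ and $\log(1/\eps)$ are polylogarithmic in $n$, one fixed set of quasipolynomially many points estimates the volume of every such semialgebraic set within $\eps$. Small error also lets us pay for union bounds. For example, each leaf of an algebraic decision tree of depth $h$ with degree $d$ tests lies in $\F_{d,h}$. Theorem~\ref{thm:main} with error $\eps2^{-h}$ therefore fools these trees with seed-length $O(d\log n)+\poly(d,h,\log(1/\eps))$.

\subsection{Outline of the construction}

Call a random vector a \emph{design} if its low order moments nearly agree with those of a standard Gaussian $X$. Our basic generator has the form introduced by Kane \cite{Kan14}: it is a sum of independent designs with geometrically decreasing weights. A hybrid argument reduces its analysis to one step, namely to showing that
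\begin{equation}\label{eq:step}
\E f\big(\sqrt{1-\tau^2}\,X+\tau Y\big)\approx\E f(X)\qquad\text{for every design }Y.
\end{equation}
The number of steps is proportional to $1/\tau^2$. So we need \eqref{eq:step} with $\tau=1/\poly(d)$ and with exponentially small error. We prove it with $\tau=1/(25d)$; for one PTF and error $\eps$, it is enough to match $O(d\log^2(d/\eps))$ moments. A single pseudorandom projection, in the spirit of \cite{KM15}, then separates $\log n$ from the other parameters.

\subsection{Matching moments and a division problem}

Replace $f$ by a smooth function $\Phi=F(p_1,\dots,p_s)$, and expand the left side of \eqref{eq:step} in powers of $\tau$ up to order $k\approx s+\log(1/\eps)$. Matching moments takes care of everything except the remainder, which is essentially $\E\ip{Y^{\otimes k}}{\nabla^k\Phi}$. The derivatives of $\Phi$ are enormous, so we would like to remove them by integrating by parts in $X$. Done directly, this costs a factor $|Y|^k\approx n^{k/2}$.

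For a halfspace with unit normal $v$ there is an easy fix. The tensor $\nabla^k\Phi$ is a multiple of $v^{\otimes k}$, so we may first project $Y^{\otimes k}$ on to that direction. In general, the chain rule shows that $\nabla^k\Phi(z)$ lies in the span of at most $2^{k+s}$ tensors $B_\beta(z)$, which are polynomial in $z$. But we cannot use the orthogonal projection on to this span, because it is discontinuous at the singularities of the $p_a$. The local methods of \cite{Kan11,OSTK21,KM22} discard a neighborhood of the boundary, and this is the source of their polynomial error.

\subsection{Smooth projectors}

Our main idea is that a slightly larger ``projector'' can always be made smooth. We construct a matrix function $\Xi$ such that
\begin{itemize}
\item $\Xi(z)B_\beta(z)=B_\beta(z)$ holds \emph{exactly}, at every point $z$;
\item the mean squared Frobenius norm of $\Xi$ is $2^{O(k)}$, regardless of $n$;
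\item the Hermite weight of $\Xi$ at degree $j$ decays like $e^{-\Omega(j/d^2)}$.
\end{itemize}
With such a $\Xi$, the argument for halfspaces goes through in every degree.

To build $\Xi$, we attach to each $z$ a Gaussian bump $\phi(z)$ of width about $1/d$. We take the orthogonal projection on to the span of \emph{all} the vectors $\phi(z)\otimes B_\beta(z)$, and compress it to the single bump $\phi(z)$. The first property is then automatic, and the third comes from the smoothness of the bumps. The second reduces to counting the polynomials of each degree.

\subsection{Other related work}

The compression just described is Berezin's covariant symbol \cite{Ber72}. Comparing the trace of a projection on to a module with its Hilbert function is an idea from Arveson's theory of the curvature invariant \cite{Arv00}. Dimension counts for low degree polynomials go back in complexity theory to Smolensky \cite{Smo87}, and our use of them is similar in spirit to the recent works \cite{CHL26,OAI26}. Integrating by parts to remove derivatives from a test function is the basic device of the Malliavin calculus \cite{Jan97}. Our proofs use no results from Berezin's or Arveson's theory, or from these recent works.

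Moment matching with noise is also studied in \cite{HKK26}, in connection with the low-degree heuristic. Random projections of Gaussian polynomials appear in \cite{GKR18}. Pseudorandom projections were used to fool functions of halfspaces in \cite{CDS19}.

We make no progress on the Boolean cube. There, the analogue of Theorem~\ref{thm:main} would give a PRG with polylogarithmic seed-length for $\mathsf{ACC}^0$, by \cite{BT94}.

\section{Preliminaries}

We use the following notation; see \cite{Jan97} for background.
\begin{enumerate}
\item $|\cdot|$ and $\ip{\cdot}{\cdot}$ are the Euclidean norm and inner product of vectors, matrices and tensors. Logarithms are to base $2$, and $C$ denotes absolute constants.
\item $X$ is a standard Gaussian vector, independent of everything else. For a scalar or tensor valued function $u$, we put $\|u\|_\theta=(\E|u(X)|^\theta)^{1/\theta}$. These norms \emph{always} refer to true Gaussian inputs.
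\item $H_\alpha$, for $\alpha\in\N^n$, are the monic Hermite polynomials, and $h_\alpha=H_\alpha/\sqrt{\alpha!}$ is the orthonormal basis. They satisfy $\partial_iH_\alpha=\alpha_iH_{\alpha-e_i}$ and $(x_i-\partial_i)H_\alpha=H_{\alpha+e_i}$. For a multi-index, $|\alpha|=\sum_i\alpha_i$.
\item $u^{=j}$ is the part of the Hermite expansion of $u$ with $|\alpha|=j$. We say that $u$ has \emph{pure degree} $j$ if $u=u^{=j}$; this notion is invariant under rotations. We have
\begin{equation}\label{eq:grad}
\|\nabla^iu\|_2^2=\sum_j j(j-1)\cdots(j-i+1)\,\|u^{=j}\|_2^2 .
\end{equation}
\end{enumerate}

\begin{fact}[Hypercontractivity \cite{Jan97}]\label{fact:hc}
If $u$ is a scalar or tensor valued polynomial of degree at most $j$ and $\theta\ge2$, then $\|u\|_\theta\le(\theta-1)^{j/2}\|u\|_2$.
\end{fact}

\begin{fact}[Carbery--Wright \cite{CW01}]\label{fact:cw}
Let $\nu$ be a log-concave probability measure on $\R^n$, and let $p$ have degree at most $d$ with $\E_\nu p^2=1$. Then $\Pr_\nu[|p|\le t]\le Cd\,t^{1/d}$ for all $t>0$.
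\end{fact}

We always scale the polynomials defining $f\in\F_{d,s}$ to have mean square $1$, replacing the zero polynomial by the constant $1$. We put
\begin{equation}\label{eq:delta}
\delta=\big(\eps/(C_0ds)\big)^d,
\end{equation}
with $C_0\ge1$ chosen so that Fact~\ref{fact:cw} gives $\Pr[|p_a|\le2\delta]\le\eps/(4s)$. The next lemma is standard and is proved in Appendix~\ref{app}.

\begin{lemma}[Smooth majorants]\label{lem:moll}
Let $f\in\F_{d,s}$ and $k\ge1$. There is a smooth $F:\R^s\to[0,1]$, all of whose derivatives are bounded, such that:
\begin{enumerate}
\item $|\partial^\beta F|\le((k+1)/\delta)^{k}$ for $|\beta|\le k$;
\item $\Phi=F(p_1,\dots,p_s)$ satisfies $\Phi\ge f$ everywhere, and $\E\Phi(X)\le\E f(X)+\eps/2$.
\end{enumerate}
\end{lemma}

Since $\F_{d,s}$ is closed under $f\mapsto1-f$, a distribution fools it with error $\eps$ as soon as it fools each such $\Phi$ with error $\eps/2$.

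\subsection{Gaussian designs}

\begin{definition}
A finitely supported random vector $Y\in\R^n$ is a \emph{$(K,\eta)$-design} if, for all polynomials $P,Q$ of degree at most $K$,
\[
\big|\E[P(Y)Q(Y)]-\E[P(X)Q(X)]\big|\le\eta\,\|P\|_2\|Q\|_2 .
\]
\end{definition}

We use only the cases $Q=1$ and $Q=P$:
\begin{equation}\label{eq:design}
|\E P(Y)-\E P(X)|\le\eta\|P\|_2,\qquad \E P(Y)^2\le(1+\eta)\|P\|_2^2 .
\end{equation}
If $P$ also depends on other independent variables, we apply these bounds after fixing those variables. Only the degree in $Y$ then matters. Designs are easy to build from small-bias spaces; see Appendix~\ref{app}.

\begin{lemma}\label{lem:design}
For $K\ge1$ and $\eta\in(0,1]$, a $(K,\eta)$-design in $\mathbb Q^n$ can be sampled from $O(K\log(n+K)+\log(1/\eta))$ random bits, in time $\poly(n,K,\log(1/\eta))$.
\end{lemma}

\section{PRGs for semialgebraic sets from designs}

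In this section we derive Theorems~\ref{thm:main} and~\ref{thm:cube} from two statements that are proved later. The first is the heart of the paper.

\begin{theorem}[Designs plus noise; see Section~\ref{sec:noise}]\label{thm:noise}
Let $0\le\tau\le1/(25d)$, and let $Y$ be a $(K,\eps)$-design with $K\ge Cd(s+\Lambda)\Lambda$. Then for every $f\in\F_{d,s}$,
\[
\big|\E f\big(\sqrt{1-\tau^2}\,X+\tau Y\big)-\E f(X)\big|\le\eps .
\]
\end{theorem}

\begin{theorem}[Pseudorandom projections; see Section~\ref{sec:proj}]\label{thm:proj}
Let $m\ge(ds/\eps)^{Cd}$. Let $Z$ be a random $n\times m$ matrix whose entries form a $(2d,1)$-design in $\R^{nm}$, and let $U$ be independent and uniform on $\Sph^{m-1}$. Then $|\E f(ZU)-\E f(X)|\le\eps$ for every $f\in\F_{d,s}$.
\end{theorem}

We now describe the basic generator. Let $u=1/(50d)$, $\tau=2u/(1+u^2)$ and $c=(1-u^2)/(1+u^2)$. These are rational, $\tau^2+c^2=1$, and $1/(26d)\le\tau\le1/(25d)$. Choose $T=O(d^3\Lambda)$ so that $4sd\,c^{2T}/\delta^2\le\eps/4$, and put $\eps'=\eps/(6sT)$.
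\begin{itemize}
\item Sample independent $(K,\eps')$-designs $Y_1,\dots,Y_{T+1}$, where $K$ is the value required by Theorem~\ref{thm:noise} for error $\eps'$.
\item Output
\begin{equation}\label{eq:gen}
W=\sum_{i=1}^{T}\tau c^{\,i-1}Y_i+c^{T}Y_{T+1}.
\end{equation}
\end{itemize}

\begin{theorem}[Basic generator]\label{thm:basic}
The explicit generator \eqref{eq:gen} fools $\F_{d,s}$ with error $\eps$ w.r.t.\ the Gaussian distribution. Its seed-length is $O\big(d^4(s+\Lambda)\Lambda^2\log(2nds\Lambda)\big)$.
\end{theorem}

\begin{proof}
Since $\log(1/\eps')=O(\Lambda)$, we have $K=O(d(s+\Lambda)\Lambda)$. The seed-length follows from Lemma~\ref{lem:design}.

Let $W_j=\sum_{i\le j}\tau c^{i-1}Y_i+c^jX$, so that $W_0=X$. We get $W_{j+1}$ from $W_j$ by replacing $X$ with $cX+\tau Y_{j+1}$. The class $\F_{d,s}$ is closed under affine substitutions, so we may fix $Y_1,\dots,Y_j$ and apply Theorem~\ref{thm:noise}. Summing over $j$ gives
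\begin{equation}\label{eq:hybrid}
|\E f(W_T)-\E f(X)|\le T\eps'\qquad\text{for all }f\in\F_{d,s}.
\end{equation}

It remains to compare $W_T$ with $W$. If $f(W)\ne f(W_T)$, then for some $a$ either $|p_a(W_T)|\le\delta$ or $|p_a(W)-p_a(W_T)|>\delta$.

The indicator of $|p_a|\le\delta$ equals $\sign(\delta+p_a)+\sign(\delta-p_a)-1$. By \eqref{eq:delta} and \eqref{eq:hybrid}, the first event has probability at most $\eps/(4s)+2T\eps'$.

For the second event, suppose first that all the $Y_i$ are true Gaussians. Then $W$ and $W_T$ are standard Gaussians with correlation $1-c^{2T}$, so
\[
\E\big(p_a(W)-p_a(W_T)\big)^2\le2\big(1-(1-c^{2T})^d\big)\le2d\,c^{2T}.
\]
By \eqref{eq:design}, putting the designs back one at a time increases this by a factor of at most $(1+\eps')^{T+1}\le2$. So the second event has probability at most $4dc^{2T}/\delta^2\le\eps/(4s)$.

The total error is at most $T\eps'+s\big(\eps/(2s)+2T\eps'\big)\le\eps$.
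\end{proof}

\subsection{PRGs on the sphere, and the Main Theorem}

Write $\hat x=x/|x|$ for $x\ne0$, and $\hat0=e_1$.

\begin{lemma}\label{lem:sphere}
If $V$ fools $\F_{2d,4s+1}$ with error $\eps$ w.r.t.\ the Gaussian distribution, then $\hat V$ fools $\F_{d,s}$ with error $\eps$ w.r.t.\ the uniform distribution on the sphere.
\end{lemma}

\begin{proof}
Let $p$ have degree at most $d$. Grouping its homogeneous parts by parity gives $|x|^dp(\hat x)=P(x)+|x|Q(x)$, where $P$ and $Q$ are polynomials of degree at most $d$ and $d-1$. The sign of this expression is determined by the signs of $P$, $Q$ and $\pm(P^2-|x|^2Q^2)$. One more PTF, $\sign(-|x|^2)$, detects $x=0$. Hence $x\mapsto f(\hat x)$ lies in $\F_{2d,4s+1}$. Finally, $\hat X$ is uniform on the sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:sphere}, it is enough to treat the Gaussian case. Let $m$ be the least value allowed by Theorem~\ref{thm:proj} for error $\eps/2$, so that $\log m=O(d\Lambda)$. If $n\le m$, use Theorem~\ref{thm:basic}.

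Otherwise, let $\hat W$ fool $\F_{d,s}$ on $\Sph^{m-1}$ with error $\eps/2$. By Theorem~\ref{thm:basic} and Lemma~\ref{lem:sphere}, this takes $O(d^5(s+\Lambda)\Lambda^3)$ bits. Sample $Z$ independently, using $O(d\log n)$ bits, and output $Z\hat W$. For fixed $Z$, the function $u\mapsto f(Zu)$ lies in $\F_{d,s}$. Therefore $|\E f(Z\hat W)-\E f(ZU)|\le\eps/2$, and Theorem~\ref{thm:proj} finishes the argument. The generator is explicit because $m<n$. Its output is a rational vector times the square root of a rational number.
\end{proof}

\subsection{PRGs on the solid cube}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
We obtain error $O(\eps)$, which suffices. Normalize the $p_a$ w.r.t.\ the uniform measure on $[0,1]^n$. Expanding in Legendre polynomials shows that on $[-1,2]^n$ each $p_a$ is Lipschitz in the $\ell_\infty$ norm, with constant $\Gamma=(Cn)^d$. Put $\delta'=\delta/(4\Gamma)$. Choose $R=O(\sqrt{\log(ns/\eps)})$ with $n\Pr[|X_1|>R]\le\eps/s$.

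Let $\Psi$ be the Gaussian distribution function, applied coordinatewise, so that $\Psi(X)$ is uniform on the cube. It is entire, and has modulus $e^{O(R^2)}$ on the complex disc of radius $2R$. By Cauchy's estimate, a Taylor polynomial $\varphi$ of degree $O(R^2+\log(1/\delta'))$ is within $\delta'$ of $\Psi$ on $[-R,R]$. The polynomials $\tilde p_a(x)=p_a(\varphi(x_1),\dots,\varphi(x_n))$ have degree $d'=O(d^2\log(nds/\eps))$. Let $\tilde f\in\F_{d',s}$ be obtained from $f$ by replacing each $p_a$ with $\tilde p_a$.

Let $W$ be the generator of Theorem~\ref{thm:basic} for $\F_{d',s}$, with error $\eps/(n+s)$. We output a rational point of $[0,1]^n$ within $\ell_\infty$ distance $\delta'$ of $\Psi(W)$. The seed-length is as claimed.

Call $x$ \emph{good} if none of the $n+s$ events $|x_i|>R$ and $|\tilde p_a(x)|\le\delta$ occurs. If $\max_i|x_i|\le R$ and $u\in[0,1]^n$ is within $\delta'$ of $\Psi(x)$, then $|p_a(u)-\tilde p_a(x)|\le\delta/2$. This has two consequences. First, $f(u)=\tilde f(x)$ when $x$ is good. Second, $\Pr[|\tilde p_a(X)|\le\delta]\le\eps/s+\eps/(4s)$, by Fact~\ref{fact:cw} on the cube.

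So the probabilities of the $n+s$ events sum to $O(\eps)$ under $X$. Up to an additive constant, the indicator of each event is a signed sum of two PTFs of degree at most $d'$. Hence the probabilities sum to $O(\eps)$ under $W$ as well. Since $W$ fools $\tilde f$, the theorem follows.
\end{proof}

\section{From matching moments to exponentially small error}\label{sec:noise}

In this section we prove Theorem~\ref{thm:noise}. We assume the following lemma, which is proved in Section~\ref{sec:smooth}. Its bound depends on neither $n$ nor $N$, nor on the coefficients of the polynomials.

\begin{lemma}[Smooth projectors]\label{lem:smooth}
Let $0<\lambda<1$ and $\rho=\sqrt{1-\lambda^2}$. Let $B_1,\dots,B_r:\R^n\to\R^N$ be polynomial maps of degree at most $\Delta$. There is a continuous function $\Xi$ from $\R^n$ to the symmetric $N\times N$ matrices such that, for all $z$ and $i$,
\[
0\preceq\Xi(z)\preceq I,\qquad \Xi(z)B_i(z)=B_i(z),
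\]
and
\[
\sum_{j\ge0}\rho^{-j}\,\|\Xi^{=j}\|_2^2\le r\Big(\frac{1+\lambda}{1-\lambda}\Big)^{\Delta}.
\]
\end{lemma}

For $0\le t<1$ and $x,y\in\R^n$, write
\begin{equation}\label{eq:rot}
c=\sqrt{1-t^2},\qquad z=cx+ty,\qquad w=cy-tx .
\end{equation}
The map $(x,y)\mapsto(z,w)$ is a rotation. Define two vectors indexed by the $\alpha\in\N^n$ with $|\alpha|=j$:
\[
\bh_j(w)=\big(h_\alpha(w)\big)_\alpha,\qquad \sD_j\Phi(z)=\big(\partial^\alpha\Phi(z)/\sqrt{\alpha!}\,\big)_\alpha .
\]
We need a formula for the Taylor coefficients, and a bound on the remainder.

\begin{lemma}\label{lem:deriv}
Let $\Phi$ be smooth, with all derivatives of polynomial growth. For fixed $y$ and $x=X$,
\[
\frac1{j!}\,\frac{d^j}{dt^j}\,\E\,\Phi(z)=c^{-j}\,\E\ip{\bh_j(w)}{\sD_j\Phi(z)} .
\]
At $t=0$ this equals $\Phi^{=j}(y)$.
\end{lemma}

\begin{lemma}[The remainder]\label{lem:rem}
Let $k=s+\lceil\log(1/\eps)\rceil+3$, and let $\Phi$ be given by Lemma~\ref{lem:moll}. Let $Y$ be a $(K,1)$-design with $K\ge Cd(s+\Lambda)\Lambda$, and let $0\le t\le1/(25d)$. Then, with $(x,y)=(X,Y)$,
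\[
\big|\E\ip{\bh_k(w)}{\sD_k\Phi(z)}\big|\le3\,(11d/c)^k .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
Take $k$ and $\Phi$ as in Lemma~\ref{lem:rem}, and let $\psi(t)=\E\Phi(\sqrt{1-t^2}\,X+tY)$. It is enough to show that $|\psi(\tau)-\psi(0)|\le\eps/2$.

For $1\le j<k$, the polynomial $\Phi^{=j}$ has Gaussian mean zero and norm at most $1$. Lemma~\ref{lem:deriv} and \eqref{eq:design} give $|\psi^{(j)}(0)|/j!\le\eps$. For $t\le\tau$, Lemmas~\ref{lem:deriv} and~\ref{lem:rem} give
\[
\frac{\tau^k|\psi^{(k)}(t)|}{k!}\le3\Big(\frac{11d\tau}{1-\tau^2}\Big)^k\le3\cdot2^{-k}\le\frac{3\eps}{16}.
\]
By Taylor's theorem, $|\psi(\tau)-\psi(0)|\le\eps\sum_{j\ge1}\tau^j+3\eps/16<\eps/2$.
\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:deriv}]
We have $dz/dt=w/c$ and $dw/dt=-z/c$. For $|\alpha|=j$ and any derivative $g$ of $\Phi$, it follows that
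\[
\frac{d}{dt}\Big(c^{-j}\E[H_\alpha(w)g(z)]\Big)=\frac{jt}{c^{j+2}}\E[H_\alpha\,g]+\frac1{c^{j+1}}\sum_i\E\big[w_iH_\alpha\,\partial_ig-z_i\,(\partial_iH_\alpha)\,g\big].
\]
Now $x=cz-tw$ and $\partial_{x_i}=c\,\partial_{z_i}-t\,\partial_{w_i}$. So Gaussian integration by parts in $x_i$ reads
\[
\E[z_iu]=\E[\partial_{z_i}u]+\frac tc\,\E[(w_i-\partial_{w_i})u].
\]
Apply this to $u=(\partial_iH_\alpha)(w)\,g(z)$, and use $\sum_i(w_i-\partial_i)\partial_iH_\alpha=jH_\alpha$. The terms containing $\E[H_\alpha g]$ cancel, and we are left with
\[
\frac{d}{dt}\Big(c^{-j}\E[H_\alpha(w)g(z)]\Big)=c^{-j-1}\sum_i\E[H_{\alpha+e_i}(w)\,\partial_ig(z)].
\]
By induction, the $j$th derivative of $\E\Phi(z)$ is $c^{-j}\sum_{|\alpha|=j}\frac{j!}{\alpha!}\E[H_\alpha(w)\partial^\alpha\Phi(z)]$, as claimed. At $t=0$ we have $(z,w)=(X,y)$, and $\E\,\partial^\alpha\Phi(X)/\sqrt{\alpha!}$ is the Hermite coefficient of $\Phi$ at $\alpha$.
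\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rem}]
All functions below are functions of $(x,y)$. Expectations refer to $(X,Y)$. Norms and Hermite expansions refer to a pair of independent true Gaussians, under which $z$ and $w$ are also independent standard Gaussians.

\paragraph{Step 1: the projector.}
Write $p=(p_1,\dots,p_s)$. By the chain rule,
\[
\sD_k\Phi(z)=\sum_{\beta\in\N^s,\ 1\le|\beta|\le k}(\partial^\beta F)(p(z))\,B_\beta(z),
\]
where each $B_\beta$ is a polynomial map of degree at most $kd$. The number of indices $\beta$ is at most $\binom{k+s}{s}\le4^k$.

Apply Lemma~\ref{lem:smooth} to the $B_\beta$ with $\lambda=1/(2d)$. For this value,
\[
\Big(\frac{1+\lambda}{1-\lambda}\Big)^d\le3,\qquad\rho\ge\frac{\sqrt3}2,\qquad1-\rho\ge\frac1{8d^2}.
\]
Put $\xi=\Xi(z)\bh_k(w)$ and $\xi_j=\Xi^{=j}(z)\bh_k(w)$. Since $\Xi$ is symmetric and fixes $B_\beta$,
\begin{equation}\label{eq:exact}
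\ip{\xi}{B_\beta(z)}=\ip{\bh_k(w)}{B_\beta(z)}\qquad\text{for all }(x,y).
\end{equation}
The function $\xi_j$ has pure degree $j+k$. The entries of $\bh_k$ are orthonormal, so $\|\xi_j\|_2=\|\Xi^{=j}\|_2$. Therefore
\begin{equation}\label{eq:decay}
\sum_j\rho^{-j}\|\xi_j\|_2^2\le12^k .
\end{equation}

\paragraph{Step 2: truncation.}
Let $L=\lceil C_1kd\log(dk/\eps)\rceil$, where $C_1\ge250$ is a large constant, and let $J=32d^2L$. We have $L+kd=O(d(s+\Lambda)\Lambda)$, so we may assume that $K\ge L+kd$.

For $j\le J$, let $\txi_j$ consist of the terms $h_\mu(x)h_\nu(y)$ of $\xi_j$ with $|\nu|<L$. For $j>J$, let $\txi_j=0$. Then $\txi=\sum_j\txi_j$ is a polynomial of degree less than $L$ in $y$. We split
\begin{equation}\label{eq:split}
\ip{\bh_k(w)}{\sD_k\Phi(z)}=\ip{\txi}{\sD_k\Phi(z)}+\sum_\beta(\partial^\beta F)(p(z))\,P_\beta,\qquad P_\beta=\ip{\bh_k(w)-\txi}{B_\beta(z)} .
\end{equation}
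Each $P_\beta$ is a polynomial of degree at most $L+kd$ in $y$.

\paragraph{Step 3: the main term.}
Let $\sD$ denote the operator $\sD_k$ acting on the $x$ variables. Then $\sD[\Phi(z)]=c^k(\sD_k\Phi)(z)$. Integrating by parts in $X$ gives
\[
\E\ip{\txi}{\sD_k\Phi(z)}=c^{-k}\,\E[\Phi(z)S],\qquad S=\sD^*\txi=\sum_{|\alpha|=k}\frac{(x-\partial_x)^\alpha\,\txi_\alpha}{\sqrt{\alpha!}},
\]
where $\txi_\alpha$ is the entry of $\txi$ with index $\alpha$.

By \eqref{eq:grad}, $\sD$ maps pure degree $j+2k$ to pure degree $j+k$, with squared norm at most $\binom{j+2k}{k}$. Its adjoint $\sD^*$ has the same norm. By the binomial theorem, $\binom{j+2k}{k}\rho^{j+k}(1-\rho)^k\le1$. Together with \eqref{eq:decay}, this gives
\[
\|S\|_2^2\le\sum_j\binom{j+2k}{k}\|\xi_j\|_2^2\le\Big(\frac{12}{\rho(1-\rho)}\Big)^k\le(11d)^{2k}.
\]
The polynomial $S$ has degree less than $L$ in $y$, and $0\le\Phi\le1$. By \eqref{eq:design},
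\begin{equation}\label{eq:mainterm}
\big|\E\ip{\txi}{\sD_k\Phi(z)}\big|\le\sqrt2\,(11d/c)^k .
\end{equation}

\paragraph{Step 4: $\txi$ is very close to $\xi$.}
Suppose that a tensor valued polynomial $u$ has degree at most $J$ in $z$ and at most $k$ in $w$. Since $\nabla_y=t\nabla_z+c\nabla_w$, equation \eqref{eq:grad} gives $\|\nabla_yu\|_2\le(t\sqrt J+\sqrt k)\|u\|_2$. Moreover $\nabla_yu$ obeys the same degree bounds. Our parameters give $t\sqrt J+\sqrt k\le0.29\sqrt L$. So for $j\le J$, iterating $L$ times and applying \eqref{eq:grad} in the $y$ variables,
\[
\|\xi_j-\txi_j\|_2\le\frac{\|\nabla_y^L\xi_j\|_2}{\sqrt{L!}}\le(0.29\sqrt e\,)^L\|\xi_j\|_2\le2^{-L}\|\xi_j\|_2 .
\]
Let $\theta=2+1/(16d^2)$, so that $\theta-1\le\rho^{-1/2}$. Note that $\rho^{1/4}\le e^{-1/(32d^2)}$, and hence $\rho^{J/4}\le2^{-L}$. By \eqref{eq:decay}, $\|\xi_j\|_2\le12^{k/2}\rho^{j/2}$. Fact~\ref{fact:hc} now yields
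\begin{align}
\|\xi-\txi\|_\theta&\le\sum_j\rho^{-(j+k)/4}\|\xi_j-\txi_j\|_2\notag\\
&\le4^k\Big(2^{-L}\sum_{j\le J}\rho^{j/4}+\sum_{j>J}\rho^{j/4}\Big)\le128\,d^2\,4^k\,2^{-L}.\label{eq:tail}
\end{align}

\paragraph{Step 5: the error term.}
Let $\theta'=64d^2+2$, so that $1/\theta+1/\theta'=1/2$. We first bound the $B_\beta$ crudely. The chain rule writes $\nabla^k\Phi$ as a sum over the partitions of $\{1,\dots,k\}$ whose blocks are labelled by elements of $\{1,\dots,s\}$. There are at most $(ks)^k$ terms. Each is a derivative of $F$ times a tensor product of at most $k$ factors $\nabla^ip_a$, whose orders $i$ sum to $k$. By \eqref{eq:grad} and Fact~\ref{fact:hc}, $\|\nabla^ip_a\|_{\theta'k}\le(\theta'k)^{d/2}d^{i/2}$. H\"older's inequality then gives
\[
\sum_\beta\|B_\beta\|_{\theta'}\le(ks)^k(\theta'k)^{kd/2}d^{k/2}\le(dk)^{O(kd)} .
\]

Since $P_\beta$ is a polynomial of degree at most $K$ in $y$, \eqref{eq:design} gives $\E|P_\beta|\le\sqrt2\|P_\beta\|_2$. On the other hand, \eqref{eq:exact} says that $P_\beta=\ip{\xi-\txi}{B_\beta(z)}$. Hence $\|P_\beta\|_2\le\|\xi-\txi\|_\theta\|B_\beta\|_{\theta'}$. By Lemma~\ref{lem:moll}, \eqref{eq:delta} and \eqref{eq:tail}, the sum over $\beta$ in \eqref{eq:split} has expected absolute value at most
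\[
\Big(\frac{k+1}\delta\Big)^k\sum_\beta\E|P_\beta|\le(dk/\eps)^{O(kd)}\,2^{-L}.
\]
The implied constant does not depend on $C_1$, so this is at most $1$ once $C_1$ is large enough. Adding \eqref{eq:mainterm} proves the lemma.
\end{proof}

\section{Pseudorandom projections from designs}\label{sec:proj}

Here the new dimension $m$ is so large that one derivative is enough.

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Let $\Phi$ be given by Lemma~\ref{lem:moll} with $k=2$. Put $z=\sqrt{1-t^2}\,X+tZU$ and $\psi(t)=\E\Phi(z)$. Since $\psi$ is continuous on $[0,1]$, it is enough to show that $|\psi'(t)|\le\eps/2$ for $t<1$. We have
\[
\psi'(t)=\E\ip{ZU}{\nabla\Phi(z)}-\frac t{\sqrt{1-t^2}}\,\E\ip{X}{\nabla\Phi(z)} .
\]
For a smooth vector field $v$ on $\R^m$ with Jacobian matrix $\nabla v$, the divergence theorem on the sphere states that
\[
(m-1)\,\E\ip{U}{v(U)}=\E\tr\big((I-UU^\top)\nabla v(U)\big).
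\]
Apply this to the first term of $\psi'$, with $v=Z^\top\nabla\Phi(z)$, and integrate the second term by parts. This gives
\[
\psi'(t)=t\,\E\ip{\nabla^2\Phi(z)}{M},\qquad M=\frac{Z(I-UU^\top)Z^\top}{m-1}-I .
\]

The Hessian $\nabla^2\Phi$ is a combination, with coefficients at most $9/\delta^2$ in absolute value, of the $s^2+s$ matrices $\nabla p_a\nabla p_b^\top$ and $\nabla^2p_a$. Let $A$ be one of these. By \eqref{eq:grad} and Fact~\ref{fact:hc}, $\|A\|_2\le3^dd$.

For fixed $X$ and $U$, the quantity $\ip{A(z)}{M}$ is a polynomial of degree at most $2d$ in $Z$. By \eqref{eq:design}, its second moment is at most twice what it would be for a Gaussian matrix $Z$. For Gaussian $Z$ and fixed $U$, the vector $z$ is a standard Gaussian and is independent of $M$. Further, $M$ is the average of $m-1$ independent copies of $GG^\top-I$, with $G$ a standard Gaussian. Since $\E\ip{A'}{GG^\top-I}^2\le2|A'|^2$ for every fixed matrix $A'$, we get
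\[
\E\ip{A(z)}{M}^2\le\frac{4\|A\|_2^2}{m-1},\qquad\text{and so}\qquad|\psi'(t)|\le\frac{36\,s^2\,3^d\,d}{\delta^2\sqrt{m-1}} .
\]
This is at most $\eps/2$ when $m\ge(ds/\eps)^{Cd}$.
\end{proof}

\section{Constructing smooth projectors}\label{sec:smooth}

In this section we prove Lemma~\ref{lem:smooth}. The only outside ingredient is Mehler's formula \cite{Jan97}: for $0\le t<1$,
\begin{equation}\label{eq:mehler}
M_t(z,z'):=\sum_\alpha t^{|\alpha|}h_\alpha(z)h_\alpha(z')=(1-t^2)^{-n/2}\exp\Big(\frac{2t\ip{z}{z'}-t^2(|z|^2+|z'|^2)}{2(1-t^2)}\Big).
\end{equation}
We begin by factoring the square root of $M_\rho$. Define
\[
q=\frac{1-\lambda}{1+\lambda},\qquad\pi_\alpha=(1-q)^nq^{|\alpha|},\qquad g_\alpha(z)=\lambda^{-n/4}\,h_\alpha\big(z/\sqrt\lambda\big)\exp\Big(-\frac{(1-\lambda)|z|^2}{4\lambda}\Big),
\]
and two sequences indexed by $\alpha\in\N^n$,
\[
\phi(z)=\big(\pi_\alpha^{1/2}g_\alpha(z)\big)_\alpha,\qquad\kappa(z)=\big(\pi_\alpha^{1/4}g_\alpha(z)\big)_\alpha .
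\]

\begin{lemma}\label{lem:frame}
The sequences $\phi(z)$ and $\kappa(z)$ lie in $\ell^2(\N^n)$, and:
\begin{enumerate}
\item $|\phi(z)|=1$ for every $z$.
\item The vectors $v_\mu=\rho^{-|\mu|/2}\,\E[h_\mu(X)\,\kappa(X)\otimes\kappa(X)]$, for $\mu\in\N^n$, are orthonormal in $\ell^2\otimes\ell^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $1-q=2\lambda/(1+\lambda)$, $1+q=2/(1+\lambda)$ and $\sqrt q=\rho/(1+\lambda)$. By \eqref{eq:mehler} with $t=q$,
\[
|\phi(z)|^2=\Big(\frac{1-q}{\lambda(1+q)}\Big)^{n/2}\exp\Big(\Big(\frac q{1+q}-\frac{1-\lambda}2\Big)\frac{|z|^2}\lambda\Big)=1 .
\]
By \eqref{eq:mehler} with $t=\sqrt q$,
\[
\ip{\kappa(z)}{\kappa(z')}=\lambda^{-n/2}\exp\Big(\frac{\rho\ip{z}{z'}}{2\lambda^2}-\Big(\frac{1-\lambda}{4\lambda^2}+\frac{1-\lambda}{4\lambda}\Big)\big(|z|^2+|z'|^2\big)\Big)=\sqrt{M_\rho(z,z')} .
\]
In particular $|\kappa(z)|^2\le\lambda^{-n/2}e^{|z|^2/4}$, so the expectation defining $v_\mu$ converges absolutely. With $X'$ an independent copy of $X$,
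\[
\ip{v_\mu}{v_\nu}=\rho^{-(|\mu|+|\nu|)/2}\,\E\big[h_\mu(X)h_\nu(X')M_\rho(X,X')\big].
\]
By the series in \eqref{eq:mehler}, this is $1$ if $\mu=\nu$ and $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $\mathcal T\subseteq\ell^2\otimes\R^N$ be the closed span of all the vectors
\[
\phi(z)\otimes B_i(z),\qquad z\in\R^n,\quad1\le i\le r .
\]
Let $Q$ be the orthogonal projection on to $\mathcal T$. By Lemma~\ref{lem:frame}, the map $V_z:u\mapsto\phi(z)\otimes u$ is an isometry from $\R^N$ into $\ell^2\otimes\R^N$. Define
\[
\Xi(z)=V_z^*\,Q\,V_z .
\]
This matrix is symmetric and satisfies $0\preceq\Xi(z)\preceq I$. It is continuous in $z$, because $\phi$ has continuous entries and constant norm. Since $V_zB_i(z)\in\mathcal T$, we have $\Xi(z)B_i(z)=V_z^*V_zB_i(z)=B_i(z)$. It remains to bound the Hermite weights.

\paragraph{Counting dimensions.}
View $Q$ as an array of $N\times N$ blocks $Q_{\alpha\beta}$, with $\alpha,\beta\in\N^n$. Let $\Pi_j$ be the projection on to the coordinates with $|\alpha|\le j$. For each $i$, the map $z\mapsto\Pi_j(\phi(z)\otimes B_i(z))$ is a positive scalar function times a vector valued polynomial of degree at most $j+\Delta$. Its values lie in the span of the $\binom{n+j+\Delta}{n}$ coefficient vectors of that polynomial. The eigenvalues of $\Pi_jQ\Pi_j$ lie in $[0,1]$, so
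\[
\sum_{|\alpha|\le j}\tr Q_{\alpha\alpha}=\tr(\Pi_jQ\Pi_j)\le\dim(\Pi_j\mathcal T)\le r\binom{n+j+\Delta}{n}.
\]
Now use $\pi_\alpha=(1-q)^{n+1}\sum_{j\ge|\alpha|}q^j$ and $\sum_{j\ge0}q^j\binom{n+j}{n}=(1-q)^{-n-1}$. We obtain
\begin{equation}\label{eq:trace}
\sum_\alpha\pi_\alpha\tr Q_{\alpha\alpha}\le r\,(1-q)^{n+1}\sum_{j\ge0}q^j\binom{n+j+\Delta}{n}\le r\,q^{-\Delta}.
\end{equation}
This is the step at which the dependence on $n$ disappears.

\paragraph{From the trace to Hermite decay.}
Put $\Theta_{\alpha\beta}=(\pi_\alpha\pi_\beta)^{1/4}Q_{\alpha\beta}$. Since $Q$ is an orthogonal projection, we have $|Q_{\alpha\beta}|=|Q_{\beta\alpha}|$ and $\sum_\beta|Q_{\alpha\beta}|^2=\tr Q_{\alpha\alpha}$. Using $\sqrt{\pi_\alpha\pi_\beta}\le(\pi_\alpha+\pi_\beta)/2$ and \eqref{eq:trace},
\begin{equation}\label{eq:hs}
\sum_{\alpha,\beta}|\Theta_{\alpha\beta}|^2\le\sum_{\alpha,\beta}\pi_\alpha|Q_{\alpha\beta}|^2=\sum_\alpha\pi_\alpha\tr Q_{\alpha\alpha}\le r\,q^{-\Delta}.
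\end{equation}

For $1\le a,b\le N$, let $\Theta^{ab}\in\ell^2\otimes\ell^2$ collect the $(a,b)$ entries of the blocks $\Theta_{\alpha\beta}$. Then
\[
\Xi(z)_{ab}=\sum_{\alpha,\beta}\phi_\alpha(z)\phi_\beta(z)(Q_{\alpha\beta})_{ab}=\ip{\Theta^{ab}}{\kappa(z)\otimes\kappa(z)} .
\]
So the Hermite coefficient of $\Xi_{ab}$ at $\mu$ equals $\rho^{|\mu|/2}\ip{\Theta^{ab}}{v_\mu}$. The $v_\mu$ are orthonormal, and Bessel's inequality gives
\[
\sum_j\rho^{-j}\|\Xi_{ab}^{=j}\|_2^2=\sum_\mu\ip{\Theta^{ab}}{v_\mu}^2\le|\Theta^{ab}|^2 .
\]
Summing over $a,b$ and applying \eqref{eq:hs} completes the proof.
\end{proof}

\appendix
\section{Deferred proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:moll}]
Let $\mathcal O\subseteq\R^s$ be the set of $u$ with $f_0(\sign(u_1),\dots,\sign(u_s))=1$. Let $\sigma=\delta/(k+1)$. Let $\omega$ be the convolution of $k$ uniform densities on $[-\sigma,\sigma]$ with one smooth density supported there. Then $\omega$ is smooth and is supported on $[-\delta,\delta]$. Placing each derivative on a different uniform factor shows that $\int|\omega^{(j)}|\le\sigma^{-j}$ for $j\le k$.

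Let $F$ be the convolution of $\omega^{\otimes s}$ with the indicator of $\mathcal O+[-\delta,\delta]^s$. The derivative bounds follow. We have $F=1$ on $\mathcal O$, so $\Phi\ge f$. Also, $F$ agrees with the indicator of $\mathcal O$ whenever all $|u_a|>2\delta$. By \eqref{eq:delta}, $\Phi(X)\ne f(X)$ with probability at most $\eps/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:design}]
Let $b=\lceil C(K\log(n+K)+\log(1/\eta))\rceil$, and let $\Psi$ be the Gaussian distribution function. For $u\in\{0,\dots,2^b-1\}$, let $\chi(u)$ be a rational number within $2^{-2b}$ of $\Psi^{-1}((u+\frac12)2^{-b})$. It can be computed in time $\poly(b)$. The function $\chi$ is increasing, and $|\chi|\le b$.

Draw $nb$ bits from a $2^{-b}$-biased distribution; by \cite{NN93} this takes $O(b+\log n)$ random bits. Read them as integers $u_1,\dots,u_n$, and output $Y=(\chi(u_1),\dots,\chi(u_n))$. Fix a monomial $x^\alpha$ of degree at most $2K$.

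Suppose first that the bits are uniform, and couple them with $X$ by setting $u_i=\lfloor2^b\Psi(X_i)\rfloor$. We have $(\Psi^{-1})'(v)=O(1/\min(v,1-v))$. So $|Y_i-X_i|=O(2^{-b/2})$ outside an event of probability $O(2^{-b/2})$, and hence $\E(Y_i-X_i)^2\le2^{-\Omega(b)}$. Replacing one factor at a time and using H\"older's inequality gives $|\E Y^\alpha-\E X^\alpha|\le2^{-\Omega(b)}b^{O(K)}$.

Next we account for the bias. The function $\chi-\chi(0)$ is a nonnegative combination of indicators of sets $\{u>u_0\}$, with total weight at most $2b$. Each such set is a disjoint union of at most $b$ subcubes. So the Fourier $\ell_1$ norm of $\chi$, as a function of $b$ bits, is at most $3b^2$. This norm is submultiplicative. Passing to biased bits therefore changes $\E Y^\alpha$ by at most $2^{-b}(3b^2)^{2K}$.

Finally, let $P$ have degree at most $K$. Expanding in Hermite polynomials shows that the absolute values of its monomial coefficients sum to at most $(n+K)^{O(K)}\|P\|_2$. Hence $Y$ is a design with error $2^{-\Omega(b)}\,b^{O(K)}(n+K)^{O(K)}$. This is at most $\eta$ when $C$ is large enough.
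\end{proof}

\end{document}
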